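\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\def\c{{\rm C}}
\def\C{{\mathbb C}}
\def\Q{{\mathcal Q}}
\def\G{{\mathcal G}}
\def\e{\epsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Large quantum groups acting on $n$ points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20G42, 46L37, 46L67}
\keywords{Quantum permutation group, maximality conjecture}

\begin{abstract}
We prove that, for every $n$, no quantum group lies strictly between the symmetric group $S_n$ and the quantum permutation group $\mathcal Q_n$. This was conjectured by Banica and Bichon, who obtained the case $n=4$ from their classification of the subgroups of $\mathcal Q_4$. For $n\geq10$ we also determine the subgroups of $\mathcal Q_n$ containing $A_n$. The proof rests on a spectral gap for the fundamental character.
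\end{abstract}

\maketitle

\section{Introduction}

Wang \cite{wa} showed that among the compact quantum groups acting faithfully on $n$ points there is a largest one, denoted $\Q_n$ or $S_n^+$. It equals $S_n$ for $n\leq3$, and is infinite for $n\geq4$. Banica and Bichon \cite{bb} listed all the quantum subgroups of $\Q_4$. No such list can be expected for larger $n$, since $\Q_5$ already contains the dual of every quotient of $\mathbb Z_2*\mathbb Z_3$. One can still ask for the top of the list. At $n=4$ it shows that $S_4$ is maximal in $\Q_4$, and \cite{bb} ends with the conjecture that $S_n$ is maximal in $\Q_n$ for all $n$.

Banica \cite{ba3} proved the case $n=5$, using the classification of subfactors of index 5 \cite{imp}. For $n\geq6$ only special kinds of intermediate quantum groups have been ruled out. These are the easy ones \cite{bcs}, and those defined by linear combinations of two \cite{ba3} or three \cite{mc} partitions. It is also known that an intermediate quantum group would share with $\Q_n$ its moments of order five, by Freslon and Speicher \cite{fr}, and of order six, by recent computer-assisted work of McCarthy \cite{mc}. The conjecture remained open for each $n\geq 6$. We prove it here.

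\begin{theorem}\label{main}
Let $\G$ be a compact quantum subgroup of $\Q_n$.
\begin{enumerate}
\item If $S_n\subset\G$, then $\G$ is $S_n$ or $\Q_n$.
\item If $A_n\subset\G$ and $n\geq10$, then $\G$ is $A_n$, $S_n$ or $\Q_n$.
\end{enumerate}
\end{theorem}

Some restriction on $n$ is needed in (2), since $A_4\subset A_5^\tau\subset\Q_4$ by \cite{bb}. The theorem comes from the following result, in which $\G$ need not contain any classical permutation. Let $u$ be the fundamental representation of $\G$, and $\chi=\sum_iu_{ii}$ its character.

\begin{theorem}\label{second}
Let $n\geq6$ and $\G\subsetneq\Q_n$. Assume that $\dim\Fix(u^{\otimes j})$ is the same for $\G$ and for $\Q_n$, for all $j\leq6$. Then the following hold.
\begin{enumerate}
\item $\G$ is infinite.
\item $n\neq6$.
\item The spectrum of $\chi$ does not meet $[n-2,n)$. If $n\geq10$, it does not meet $[n-3,n)$.
\end{enumerate}
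\end{theorem}

In particular such a $\G$ contains no transposition. The idea for (3) is as follows. Take a shortest invariant vector of $\G$ which is orthogonal to those of $\Q_n$, and form its reduced density matrix on slightly more than half of the tensor legs. The trace of this matrix against a permutation in $\G$ can be computed exactly, by passing to the complementary legs. After a quarter turn, the same number is a coefficient of an intertwiner whose new part involves only representations of large dimension, and so has small norm. The two evaluations are incompatible when the permutation has many fixed points.

The density matrix is one of the quadratic tangles studied by Jones \cite{jo}. The estimate was suggested by \.Zuk's criterion for property (T) \cite{zu}, whose quantum version is due to Vaes and Valvekens \cite{vv}. The use of large multiplicities to bound a norm is the device of Sarnak--Xue \cite{sx} and Gowers \cite{go}.

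Section 2 fixes notation, and Section 3 treats the moments of order at most six. The spectral gap is established in Sections 4--6, and gives Theorem \ref{main} for $n\geq7$. Sections 7--8 settle $n=6$, and Section 9 lists some remaining questions.

\section{Quantum permutation groups and planar algebras}

Let $n\geq4$ and $\G\subset\Q_n$. We denote by $\c(\G)$ the universal $\c^*$-algebra of $\G$, generated by the projections $u_{ij}$, and by $h$ its Haar state. We put $H=\C^n$ and
$$c_j=h(\chi^j)=\dim\Fix(u^{\otimes j}).$$
The invariant vectors of $S_n$ are spanned by the partitions. Those of $\Q_n$ are spanned by the noncrossing partitions, and for $\Q_n$ the $c_j$ are the Catalan numbers $C_j$ \cite{ba0,bc}.

\begin{definition}
The \textbf{level} of $\G$ is the least integer $k$ such that $c_k>C_k$.
\end{definition}

By Tannaka--Krein duality \cite{wo}, the level is finite if and only if $\G\neq\Q_n$.

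Assume from now on that $n\geq 6$ and $2\leq k<\infty$. The spaces $\Fix(u^{\otimes j})$ then form a subfactor planar algebra with loop parameter $\delta=\sqrt n$, in which the noncrossing partitions span the Temperley--Lieb part $TL$ \cite{ba1,ba2}. We refer to \cite{jo,kl} for the standard facts recalled below.

Regions are black or white, and a copy of $H$ is a black band bounded by two strings. We write $\Hom(a,b)$ for the space of elements with $a$ lower and $b$ upper endpoints. The leftmost region can have either colour, which we omit from the notation. When it is white, $\Hom(2a,2b)=\Hom(u^{\otimes a},u^{\otimes b})$. Closing all strings gives the trace $\Tr$, and the norm $\|x\|^2=\Tr(x^*x)$ is invariant under rotations. The symbol $1$ denotes one vertical string. The cap joining strings $i$ and $i+1$ is $\e_i\in\Hom(m,m-2)$.

Write $\delta=q+q^{-1}$ with $q>1$, and put
$$\omega=q-q^{-1},\qquad[j]=\frac{q^j-q^{-j}}{\omega},\qquad\alpha_j=\frac{[j]^2}{[2j]}.$$
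We have $[j+1]>q[j]$, and $\alpha_j$ increases to $1/\omega$. The Jones--Wenzl projection $f_j\in\End(j)$ has trace $[j+1]$, and its left and right partial traces are $\frac{[j+1]}{[j]}f_{j-1}$. Iterating Wenzl's recursion gives
\begin{equation}\label{wenzl}
f_m=(f_{m-1}\otimes1)\Big({\rm id}+\sum_{i=1}^{m-1}(-1)^{m-i}\frac{[i]}{[m]}\e_{m-1}^*\e_i\Big).
\end{equation}
With $t_b=(f_b\otimes f_b)\e_b^*f_{2b-2}$ we also have the orthogonal decomposition
\begin{equation}\label{cg}
f_b\otimes f_b=f_{2b}+\alpha_bt_bt_b^*+R_b,\qquad t_b^*t_b=\alpha_b^{-1}f_{2b-2},
\end{equation}
where $R_b$ is a combination of diagrams factoring through $2b-4$ strings.

All elements with fewer than $2k$ endpoints lie in $TL$. Let $W$ be the set of elements with exactly $2k$ endpoints which are orthogonal to $TL$. It is stable under rotations.

\begin{lemma}\label{basic}
The following hold.
\begin{enumerate}
\item Every cap kills $W$. Thus $x=f_bxf_a$ for $x\in W\cap\Hom(a,b)$, and $f_k\End(k)f_k=\C f_k\oplus (W\cap\End(k))$.
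\item If $x=xf_j$ with $j<k$, then $x^*x=\|x\|^2f_j/[j+1]$.
\item If $x=xf_k$, then $x^*x\leq\delta\|x\|^2f_k/[k]$.
\end{enumerate}
\end{lemma}

\begin{proof}
A capped element of $W$ lies in $TL$ and is orthogonal to $TL$, which gives (1). Assertion (2) holds because $f_j\End(j)f_j=\C f_j$. For (3), let $0\neq p\leq f_k$ be a projection. Its right partial trace is a nonzero multiple of $f_{k-1}$, so $(p\otimes1)\e_k^*f_{k-1}$ embeds $f_{k-1}$ into $p\otimes1$. Hence $\delta\Tr(p)\geq[k]$. Now take for $p$ the top spectral projection of $x^*x$.
\end{proof}

\section{Small levels}

The result of this section is essentially known: level 5 was excluded by Freslon and Speicher \cite{fr}, and level 6 by McCarthy \cite{mc}. We include a proof which needs no computer.

\begin{proposition}\label{small}
Let $\G\subsetneq\Q_n$. Assume that $S_n\subset\G$ with $n\geq6$, or that $A_n\subset\G$ with $n\geq8$. Then either $\G\subset S_n$, or $k\geq7$.
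\end{proposition}

\begin{proof}
Since $A_n$ is $(n-2)$-transitive, in both cases the $\G$-invariant vectors in $H^{\otimes j}$, $j\leq6$, are $S_n$-invariant. Partitions of at most three points are noncrossing, so $k\geq4$. If $k=4$, then $c_4=15$. The flip is then an intertwiner, so $\c(\G)$ is commutative and $\G\subset S_n$.

Every partition of five cyclically ordered points has a singleton, or two neighbours in the same block. If $k=5$, Lemma \ref{basic}(1) shows that $W$ is orthogonal to all partitions, so it is zero, which is absurd.

Assume that $k=6$. In the planar algebra of $S_n$, with white on the left, a projection on an even (resp. odd) number of strings is a representation of $S_n$ (resp. $S_{n-1}$). Its trace is the dimension (resp. $\delta$ times the dimension). Adding a string on the right is restriction or induction. Label the irreducible representations $V_\lambda$ of $S_n$ and $V'_\lambda$ of $S_{n-1}$ by Young diagrams with the first row removed. The branching rule gives
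\begin{gather*}
f_4=V_2+V_{11},\qquad f_5=V'_1+V'_2+V'_{11},\\
f_6=V_1+V_2+V_{11}+V_3+2V_{21}+V_{111}.
\end{gather*}
Let $e_\lambda\leq f_5$ and $z_\lambda\leq f_6$ be the isotypic projections. Then
$$e_1\otimes1=V_1+V_2+V_{11},\quad e_2\otimes1=V_2+V_3+V_{21},\quad e_{11}\otimes1=V_{11}+V_{21}+V_{111},$$
and the numbers $\theta_\lambda=\Tr(e_\lambda)/[6]$ are
$$\theta_1=\frac{n-2}{(n-1)(n-3)},\qquad\theta_2=\frac{n-4}{2(n-3)},\qquad\theta_{11}=\frac{n-2}{2(n-1)}.$$
If a projection $p\leq f_5\otimes1$ is an intertwiner of $\G$, its right partial trace is a multiple of $f_5$. Therefore
\begin{equation}\label{flat}
\Tr(p(e_\lambda\otimes1))=\theta_\lambda\Tr(p).
\end{equation}

We compute $w_\lambda=\Tr(z_\lambda(e_1\otimes1))$. Clearly $w_1=n-1$ and $w_3=w_{21}=w_{111}=0$. Let $E=f_5\otimes1-f_6$, which is a copy of $f_4$. For $\lambda=2$ or $11$, the representation $V_\lambda$ occurs twice in $f_5\otimes1$. It occurs once in each of $f_6$ and $E$, and also once in each of $e_1\otimes1$ and $e_\lambda\otimes1$. Two rank one projections in $M_2(\C)$ have the same scalar product as their complements. Hence, by \eqref{flat},
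$$w_\lambda=\Tr(E(e_\lambda\otimes1))=[5]\,\theta_\lambda,\qquad\text{where }[5]=n^2-3n+1.$$

Since $k=6$, there is a $\G$-invariant projection $0\neq p\lneq f_6$. Replacing $p$ by $f_6-p$ if necessary, we can assume that it contains at most one of $V_1,V_2,V_{11}$. By \eqref{flat} with $\lambda=1$, it contains exactly one, and the integer $\Tr(p)$ equals respectively
$$\frac{(n-1)^2(n-3)}{n-2},\qquad\frac{[5](n-1)(n-4)}{2(n-2)},\qquad\frac{[5](n-3)}{2}.$$
The first two are not integers, because $n-2$ is prime to $n-1$, $n-3$ and $[5]$, and does not divide $n-4$. In the third case, counting dimensions gives
\begin{align*}
3[5](n-3)={}&3(n-1)(n-2)+a\,n(n-1)(n-5)\\
&+2b\,n(n-2)(n-4)+c\,(n-1)(n-2)(n-3)
\end{align*}
with $a,c\in\{0,1\}$ and $b\in\{0,1,2\}$. Reducing modulo $n-2$ shows that $n-2$ divides $9$, so $n=11$. Reducing modulo $n$ shows that $n$ divides $9$ or $15$, a contradiction.
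\end{proof}

\section{Twisted traces}

In Sections 4 and 5 we fix $\mu>2$ such that $\mu^2$ is in the spectrum of $\chi$. We write $\mu=r+r^{-1}$ with $r>1$, and $\{j\}=(r^j-r^{-j})/(r-r^{-1})$. The constructions of this section are concrete versions of those in the annular representation theory of \cite{jr,pv,gj}.

There is a representation of $\c(\G)$ on a Hilbert space $K$ with a unit vector $\Omega$ such that $\chi\Omega=\mu^2\Omega$. Let $\phi$ be the corresponding state. For multi-indices $I,J$ put $u_{JI}=u_{j_1i_1}\cdots u_{j_mi_m}$, and define
$$\tau(x)=\sum_{I,J}x_{IJ}\,\phi(u_{JI}),\qquad x\in\End(u^{\otimes m}).$$
The intertwining relations give $\tau(xy)=\tau(yx)$. Tensoring $x$ by ${\rm id}_H$ on either side multiplies $\tau(x)$ by $\mu^2$. We extend $\tau$ to all the spaces $\End(m)$ by adding a string on each black side, and dividing by $\mu$ for each added string. Then, for all colours and all $x\in\Hom(a,b)$, $y\in\Hom(b,a)$, $z\in\End(m)$,
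\begin{equation}\label{trace}
\tau(xy)=\tau(yx),\qquad\tau(1\otimes z)=\tau(z\otimes1)=\mu\tau(z).
\end{equation}
Wenzl's recursion gives $\tau(f_{j+1})=\mu\tau(f_j)-\tau(f_{j-1})$, so $\tau(f_j)=\{j+1\}$.

For $x\in\End(a+b)$, let $x^{a,b}\in\Hom(2b,2a)$ be its clockwise \textbf{quarter turn}. The $2b$ endpoints in the $b$ rightmost columns of $x$ become the lower endpoints, and the other $2a$ become the upper ones. The left and right sides of $x$ become the central gaps of the upper and lower rows.

\begin{lemma}\label{pos}
For each colour of the outer regions, there is a $*$-representation of the spaces $\Hom(2b,2a)$ by operators between Hilbert spaces $K_b\to K_a$, and there are vectors $\Omega_a\in K_a$, such that
$$\tau(x)=\langle\Omega_a,x^{a,b}\Omega_b\rangle.$$
Moreover $\e_b\Omega_b=\mu\Omega_{b-1}$, and for $i\neq b$ we have $\e_i\Omega_b=\e_j^*\Omega_{b-2}$ for some $j$.
\end{lemma}

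\begin{proof}
Consider first the white case, and put $K_b=K\otimes H^{\otimes b}$. Denote reversal of a multi-index by a bar. For $b$ even, let
$$\Omega_b=\sum_{I,J}u_{JI}\Omega\otimes e_{J\bar I},$$
where $I,J$ have length $b/2$. If $a,b$ are even, $x^{a,b}$ sends $e_{J'\bar{I'}}$ to $\sum_{I,J}x_{II',JJ'}\,e_{\bar JI}$. Since $u_{\bar J\bar I}=u_{JI}^*$, we get
$$\langle\Omega_a,x^{a,b}\Omega_b\rangle=\sum x_{II',JJ'}\,\phi(u_{JI}u_{J'I'})=\tau(x).$$
For $b$ odd, put $\Omega_b=\mu^{-1}\e_{b+1}\Omega_{b+1}$. The formula for all $a,b$ follows from \eqref{trace} and
\begin{equation}\label{addstring}
x^{a,b}\e_{b+1}=(x\otimes1)^{a,b+1},\qquad\e_{a+1}^*x^{a,b}=(1\otimes x)^{a+1,b}.
\end{equation}

In the black case, let $y$ act as $1\otimes y\otimes1$ in the white representation, and use the vectors $\delta^{-1/2}\Omega_{a+1}$. This works because $1\otimes x^{a,b}\otimes1$ is the quarter turn of $\e_{a+1}^*x\e_{a+1}$, on which $\tau$ takes the value $\delta\tau(x)$.

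Finally, replace each $K_b$ by the closed span of the vectors $y\Omega_a$. The last two identities can then be tested against these vectors. The first follows from \eqref{trace} and \eqref{addstring}. For the second, note that a noncentral cap under $x^{a,b}$ is a cap at the bottom of $x$, or a cup at its top. The trace property moves it to the opposite side of $x$, which amounts to replacing $\e_i\Omega_b$ by $\e_j^*\Omega_{b-2}$.
\end{proof}

We put $v_b=f_{2b}\Omega_b$ and $N_b=\|v_b\|^2$, so that $N_0=1$. Formulae of the following type go back to \cite{jr}.

\begin{lemma}\label{norms}
For both colours and all $b\geq1$ we have $t_b^*\Omega_b=\mu v_{b-1}$ and
$$N_b=\frac{[2b]^2-\mu^2[b]^2}{[2b][2b-1]}\,N_{b-1}\leq qN_{b-1}.$$
\end{lemma}

\begin{proof}
By Lemma \ref{pos}, $f_{2b-2}D\e_i\Omega_b=0$ whenever $i\neq b$ and $D\in TL$. Every diagram in the expansion of $f_b\otimes f_b$, except the identity, has a noncentral cap at the bottom. This gives the first formula. For the same reason \eqref{wenzl} gives
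$$v_b=w+(-1)^b\frac{\mu[b]}{[2b]}w',$$
where $w=(f_{2b-1}\otimes1)\Omega_b$ and $w'=(f_{2b-1}\otimes1)\e_{2b-1}^*v_{b-1}$. We have $w'\perp v_b$, and the right partial trace of $f_{2b-1}$ gives $\|w'\|^2=\frac{[2b]}{[2b-1]}N_{b-1}$.

In $\|w\|^2=\langle\Omega_b,(f_{2b-1}\otimes1)\Omega_b\rangle$, undoing the quarter turn makes the last string into a cup. Moving it to the opposite side by \eqref{trace} closes the first string of $f_{2b-1}$. So $\|w\|^2=\frac{[2b]}{[2b-1]}N_{b-1}$ too, where by induction $N_{b-1}$ does not depend on the colour. Pythagoras' theorem gives the recursion.

Since $\mu>2$, with $z=q^{-2b}$ the factor in the recursion is at most
$$\frac{[2b]^2-4[b]^2}{[2b][2b-1]}=q\,\frac{(1-z)^3}{(1+z)(1-q^2z^2)}\leq q.\qedhere$$
\end{proof}

\section{The quadratic inequality}

Fix $s\in W\cap\Hom(k-1,k+1)$ with $\|s\|=1$. By Lemma \ref{basic} we have $s^*s=f_{k-1}/[k]$. Consider
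$$\eta=ss^*-\frac{f_{k+1}}{[k+2]}\in\End(k+1).$$
Since $\eta=f_{k+1}\eta f_{k+1}$ and $\Tr(\eta)=0$, this element is orthogonal to $TL$. Using the trace properties of $\Tr$ and $\tau$, we find
\begin{equation}\label{exact}
\|\eta\|^2=\frac1{[k]}-\frac1{[k+2]},\qquad\tau(\eta)=\frac{\{k\}}{[k]}-\frac{\{k+2\}}{[k+2]}.
\end{equation}
Let $\zeta,\zeta'\in W\cap\End(k)$ be the left and right partial traces of $\eta$. The next lemma does not involve $\mu$.

\begin{lemma}\label{dec}
Let $a+b=k+1$ with $a,b\geq1$, and put $y=f_{2a}\eta^{a,b}f_{2b}$. Then
\begin{gather*}
\eta^{a,b}=y+\alpha_a\,t_a\,\zeta^{a-1,b}+\alpha_b\,(\zeta')^{a,b-1}\,t_b^*,\\
\|\eta\|^2=\|y\|^2+\alpha_a\|\zeta\|^2+\alpha_b\|\zeta'\|^2.
\end{gather*}
\end{lemma}

\begin{proof}
We have $\eta^{a,b}=(f_a\otimes f_a)\eta^{a,b}(f_b\otimes f_b)$, and we insert \eqref{cg} on both sides. A composition of $\eta^{a,b}$ with Temperley--Lieb diagrams is orthogonal to $TL$, so it vanishes if it has fewer than $2k$ endpoints. This removes the terms containing $R_a$ or $R_b$, and the term containing both $t_a$ and $t_b$. Also
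$$t_a^*\eta^{a,b}=f_{2a-2}\e_a\eta^{a,b}=\zeta^{a-1,b},$$
and likewise $\eta^{a,b}t_b=(\zeta')^{a,b-1}$. The three remaining terms are orthogonal, and \eqref{cg} gives their norms.
\end{proof}

\begin{proposition}\label{ineq}
Assume that $k\geq7$, and put $M=\max(\mu^2,n-2)$. Then
$$|\tau(\eta)|^2\leq\frac{2MN_3^2\,q^{k-6}}{\omega\,[k-1]}\,\|\eta\|^2.$$
\end{proposition}

\begin{proof}
Put $\lambda=M/\omega$. Then $\mu^2\alpha_j\leq\lambda$ for all $j$. Since $\delta\omega=q^2-q^{-2}<n-2$, we also have $q<\delta<\lambda$. Lemmas \ref{pos}, \ref{norms} and \ref{dec} give
\begin{equation}\label{three}
\tau(\eta)=\langle v_a,yv_b\rangle+\mu\alpha_a\tau(\zeta)+\mu\alpha_b\tau(\zeta').
\end{equation}
For $x\in W\cap\End(k)$ and $2l<k$, we have $\tau(x)=\langle v_{k-l},x^{k-l,l}v_l\rangle$. Hence, by Lemma \ref{basic}(2),
\begin{equation}\label{lin}
|\tau(x)|^2\leq\frac{N_lN_{k-l}}{[2l+1]}\,\|x\|^2.
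\end{equation}

Assume first that $k=2m+1$, and take $a=m+2$, $b=m$. Lemma \ref{basic}(2) gives
$$|\langle v_a,yv_b\rangle|^2\leq\frac{N_mN_{m+2}}{[k]}\|y\|^2\leq B\|y\|^2,\qquad B=\frac{\lambda N_mN_{m+1}}{[k]}.$$
By \eqref{lin} with $l=m$, the squared moduli of the other two terms in \eqref{three} are at most $B\alpha_a\|\zeta\|^2$ and $B\alpha_b\|\zeta'\|^2$. Cauchy--Schwarz and Lemma \ref{dec} give $|\tau(\eta)|^2\leq3B\|\eta\|^2$. We conclude using $N_mN_{m+1}\leq N_3^2q^{k-6}$ and $3/[k]<2/[k-1]$.

Assume now that $k=2m$, and take $a=m+1$, $b=m$. Write $z=(\zeta')^{m+1,m-1}$ and $B=\lambda N_{m-1}N_{m+1}/[k-1]$. The first and third terms in \eqref{three} add up to
$$\langle v_{m+1},\,yv_m+\mu\alpha_mzv_{m-1}\rangle.$$
The two vectors on the right are orthogonal, since $y^*z\in f_k\Hom(k-2,k)f_{k-2}=0$. By Lemma \ref{basic},
\begin{gather*}
\|yv_m\|^2\leq\frac{\delta N_m}{[k]}\|y\|^2\leq\frac{\lambda N_{m-1}}{[k-1]}\|y\|^2,\\
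\|\mu\alpha_mzv_{m-1}\|^2\leq\frac{\lambda N_{m-1}}{[k-1]}\,\alpha_m\|\zeta'\|^2.
\end{gather*}
So the sum of these two terms has squared modulus at most $B(\|y\|^2+\alpha_b\|\zeta'\|^2)$. By \eqref{lin} with $l=m-1$, the remaining term has squared modulus at most $B\alpha_a\|\zeta\|^2$. Hence $|\tau(\eta)|^2\leq2B\|\eta\|^2$. Since $m\geq4$, we have $N_{m-1}N_{m+1}\leq N_3^2q^{k-6}$, which gives the result.
\end{proof}

\section{The spectral gap}

We now compare Proposition \ref{ineq} with the exact values \eqref{exact}. Put
$$\gamma_n=\begin{cases}2+\sqrt6&\text{if }n=6,\\ n-2&\text{if }n=7,8,9,\\ n-3&\text{if }n\geq10.\end{cases}$$

\begin{theorem}\label{gap}
If $n\geq6$ and $7\leq k<\infty$, the spectrum of $\chi$ does not meet $[\gamma_n,n)$.
\end{theorem}

\begin{proof}
Suppose that $\mu^2\in[\gamma_n,n)$ is in the spectrum. Since $\gamma_n\geq2+\delta$, we have $r^2\geq q$. Put
$$\Sigma_j=\sum_{0\leq i<j/2}\{j-2i\}[j-2i].$$
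From $[j+2]=(n-2)[j]-[j-2]$ and $\{j+2\}=(\mu^2-2)\{j\}-\{j-2\}$ we get, by induction,
$$\{k\}[k+2]-\{k+2\}[k]=(n-\mu^2)\Sigma_k.$$
By Lemma \ref{norms} we have $N_3=(n-\mu^2)U$, where
$$U=\frac{((n-2)^2-\mu^2)(n(n-3)^2-\mu^2)}{\sqrt n\,(n-2)(n-3)(n^2-3n+1)}.$$
After cancelling $(n-\mu^2)^2$, Proposition \ref{ineq} reads
$$\Sigma_k^2\leq\frac{2MU^2q^{k-6}}{\omega}\cdot\frac{[k]}{[k-1]}\cdot[k+2]\cdot([k+2]-[k]).$$
The last three factors are at most $q/(1-q^{-12})$, $q^{k+2}/\omega$ and $q^{k+1}(1+q^{-16})$. As $q^2\geq2+\sqrt3$, we obtain
$$\Sigma_k^2\leq2.002\,MU^2q^{3k-2}/\omega^2.$$
Comparing term by term, $\Sigma_{j+1}\geq rq\Sigma_j\geq q^{3/2}\Sigma_j$. So the inequality for $k$ implies the one for $7$:
\begin{equation}\label{seven}
\Sigma_7\leq1.415\,\sqrt M\,U\,q^{19/2}/\omega.
\end{equation}

With $y=\mu^2-2$, we have
$$\Sigma_7=[7](y^3+y^2-2y-1)+[5](y^2+y-1)+[3](y+1)+1.$$
For $2\leq\mu\leq\delta$, the function $\Sigma_7/\sqrt M$ increases with $\mu$, and $U$ decreases. Thus \eqref{seven} also holds at $\mu^2=\gamma_n$. We show that it is false there.

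For $n=6$, we have $\Sigma_7=456+308\sqrt6>1210$. Also $\sqrt MU<2.17$, $q^{19/2}<521$ and $\omega=\sqrt2$, so the right side is less than $1132$.

For $n=7$, we have $\Sigma_7=139\cdot29+29\cdot11+6\cdot4+1=4375$. Also $\sqrt MU=\frac{107}{29}\sqrt{5/7}<3.119$, $q^{19/2}<1707$ and $\omega=\sqrt3$, so the right side is less than $4350$.

For $n\geq8$, we have $M=n-2$. Bounding $U$ by its value at $\mu^2=n-3$ gives
$$\sqrt MU<\frac{n^2-5n+7}{\sqrt{n(n-2)}}<n-3.$$
Moreover $\Sigma_7>[7](y+1)(y^2-2)$, $[7]>0.999\,q^7/\omega$ and $q^2<n-2$. So \eqref{seven} implies
$$(y+1)(y^2-2)<1.42\,(n-3)(n-2)^{5/4}.$$
For $n=8$, $y=4$, the left side is $70$ and the right side is below $67$. For $n=10$, $y=5$, the left side is $138$ and the right side is below $134$. Along each of the lines $y=n-4$ and $y=n-5$, the quotient of the left side by the right side increases. Hence the inequality fails in all cases.
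\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $n\neq6$]
For $n\leq3$ we have $\Q_n=S_n$. The case $n=4$ is in \cite{bb}, and the case $n=5$ is \cite[Theorem 7.10]{ba3}. Let $n\geq7$, and suppose that $\G$ is neither $\Q_n$ nor a subgroup of $S_n$. Then $7\leq k<\infty$ by Proposition \ref{small}.

A permutation in $\G$ defines a character of $\c(\G)$, whose value at $\chi$ is the number of fixed points. In case (1), a transposition puts $n-2$ in the spectrum of $\chi$. In case (2), a $3$-cycle puts $n-3$ there. Both contradict Theorem \ref{gap}.
\end{proof}

\section{Finite quantum groups}

At $n=6$ the value $n-2$ lies outside the gap, and we will show instead that the level is never in $[7,\infty)$. We begin with finite quantum groups, for which the argument works for any $n$.

We use Siegel's theorem \cite[Theorem III]{si}: if $x\neq1$ is a totally positive algebraic integer, the average of its conjugates is at least $3/2$. Its application to zeros of characters is classical; see \cite{sc} for its uses in fusion categories.

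\begin{theorem}\label{finite}
Every finite quantum subgroup of $\Q_n$, $n\geq4$, has level at most $6$.
\end{theorem}

\begin{proof}
The Haar state of a finite quantum group is the normalized trace of the regular representation of $\c(\G)$. The eigenvalues of $\chi$ in this representation are nonnegative. They are algebraic integers, since $\chi$ belongs to the character ring. Their power sums $c_j\dim\c(\G)$ are rational, so they form, with multiplicities, a union of Galois orbits.

Assume that $k\geq7$, and let $m_0,m_1$ be the proportions of eigenvalues equal to $0,1$. By Siegel's theorem,
$$1=h(\chi)\geq m_1+\tfrac32(1-m_0-m_1),$$
that is, $3m_0+m_1\geq1$. Consider the polynomials
$$p_0=1,\quad p_1=x-1,\quad p_2=x^2-3x+1,\quad p_3=x^3-5x^2+6x-1.$$
The elements $p_i(\chi)$ are the characters of $f_0,f_2,f_4,f_6$, so they are orthonormal. The polynomial $p=p_0-2p_1+3p_2-3p_3$ satisfies $p(0)=9$ and $p(1)=-5$. Hence
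$$23=h(p(\chi)^2)\geq81m_0+25m_1\geq25(3m_0+m_1)\geq25,$$
a contradiction.
\end{proof}

\section{Quantum groups acting on 6 points}

The planar algebra has two principal graphs, one for each colour on the left. Their vertices are the classes of minimal projections. The trace defines a function $d\geq1$ on the vertices, which is an eigenvector with eigenvalue $\delta$. On either graph $\Gamma$, the number of $2j$-loops at the root is $c_j$, so that $\|\Gamma\|^2=\lim c_j^{1/j}$. Both graphs are infinite if $\G$ is.

Each graph starts with the segment $f_0,\ldots,f_{k-1}$. The other edges at $o=f_{k-1}$, which we call \textbf{outward}, correspond to the terms in a decomposition of $f_k$ into minimal projections. There are at least two of them. An outward edge is \textbf{pendant} if it starts a path which ends at a leaf, and whose inner vertices have degree $2$.

\begin{lemma}\label{graph}
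Assume that $n=6$, that $7\leq k<\infty$, and that $\G$ is infinite. Then each principal graph has exactly two outward edges, one of which is pendant.
\end{lemma}

\begin{proof}
The spectral measure of $\chi$ with respect to $h$ has mass $\lim c_j/6^j$ at the point $6$. Now $c_j/6^j$ is a return probability for the irreducible Markov chain with transitions $\Gamma_{XY}d(Y)/(\delta d(X))$. This chain has the invariant measure $d^2$, of infinite mass, so the limit is $0$. By Theorem \ref{gap}, the spectral measure is supported in $[0,2+\sqrt6)$.

Put $\mu=(2+\sqrt6)^{1/2}$, and define $r$ and $\{j\}$ as before. We have $\|\Gamma\|<\mu$. Applying $(\mu-\Gamma)^{-1}$ to the Dirac mass at the root gives a strictly positive function $g$ with $\Gamma g\leq\mu g$. For an oriented edge $e$ from $X$ to $Y$, put $\theta(e)=g(Y)/g(X)$. The sum of $\theta$ over the edges leaving any vertex is at most $\mu$. Therefore
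$$\theta(e)\geq\Big(\mu-\sum_{e'}\theta(e')\Big)^{-1},$$
where $e'$ runs over the edges leaving $Y$ other than the reverse of $e$.

By induction, $\theta(e)\geq\{j\}/\{j+1\}$ if $e$ starts a non-backtracking path of length $j$. In particular $\theta(e)\geq1/\mu$ always, and $\theta(e)\geq1/r$ if $e$ starts an infinite such path. Since $2/\mu\geq1/r$ and $(\mu-1/r)^{-1}=1/r$, we also have $\theta(e)\geq1/r$ if $e$ starts such a path leading to a vertex of degree at least $3$. Thus $\theta(e)\geq1/r$ for every outward edge which is not pendant. There is at least one such edge, because $\Gamma$ is infinite.

If the conclusion fails, there are at least three outward edges, or there are two which are not pendant. In both cases the outward edges contribute at least $2/r$ to the sum at $o$. The edge towards the root contributes at least $\{6\}/\{7\}$, so
$$\{6\}/\{7\}\leq\mu-2/r=r-1/r.$$
But $\{6\}/\{7\}=5\mu/(5+4\sqrt6)>0.71$, while $r-1/r=(\sqrt6-2)^{1/2}<0.68$.
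\end{proof}

The last step is a triple point obstruction, of the kind found in \cite{jo}.

\begin{theorem}\label{six}
Every proper quantum subgroup of $\Q_6$ has level at most $6$.
\end{theorem}

\begin{proof}
Assume that $k\geq7$. By Theorem \ref{finite}, Lemma \ref{graph} applies. For either colour, $f_k$ is then the sum of two inequivalent minimal projections $X,Z$, where $X$ is the first of the $j$ vertices of a pendant path. The eigenvector equation along this path gives $d(X)=[k][j]/[j+1]<[k]/q$. Since $d(X)+d(Z)=[k+1]$, the ratio $\beta=d(Z)/d(X)$ satisfies
$$\beta>q^2-1=1+\sqrt3.$$

Each of the elements $\zeta,\zeta'$ of Section 5 has the form $xx^*-f_k/[k+1]$, where $x\in W\cap\End(k)$ is a rotation of $s$. Such an $x$ is a combination of $X$ and $Z$ with trace $0$ and norm $1$. Thus $xx^*=(\beta X+\beta^{-1}Z)/[k+1]$, and
$$\Big\|xx^*-\frac{f_k}{[k+1]}\Big\|^2=\frac{(\beta-1)^2}{\beta\,[k+1]}>\frac{1.09}{[k+1]}.$$
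We apply Lemma \ref{dec} with $a=4$ and $b=k-3\geq4$. Here $[4]=4\sqrt6$, $[7]=71$, $[8]=56\sqrt6$ and $[9]=265$, so $\alpha_b\geq\alpha_4>0.69$. We get
$$1.5<2\cdot0.69\cdot1.09<\frac{[k+1]}{[k]}-\frac{[k+1]}{[k+2]}\leq\frac{[8]}{[7]}-\frac{[8]}{[9]}<1.42,$$
a contradiction.
\end{proof}

Theorem \ref{six} and Proposition \ref{small} give the case $n=6$ of Theorem \ref{main}, whose proof is now complete. Theorem \ref{second} follows from Theorems \ref{finite}, \ref{six} and \ref{gap}.

\section{Concluding remarks}

Banica and Bichon asked whether the classical bound on multiple transitivity has a quantum counterpart \cite[Section 12]{bb}. Theorem \ref{finite} gives one for finite quantum groups, with the level measuring transitivity. It is sharp: the quantum group $A_5^\tau\subset\Q_4$ has graph $\tilde E_8$, and hence level $6$.

We do not know whether, for $n\geq7$, there is an infinite proper subgroup of $\Q_n$ of level at least $7$. This is a special case of Jones' question on supertransitivity \cite{jo}. Theorem \ref{second} shows only that its fundamental character would have a spectral gap.

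Finally, our estimates leave open the determination of the quantum groups between $A_n$ and $\Q_n$ for $5\leq n\leq9$.

\begin{thebibliography}{99}

\bibitem{ba0} T. Banica, Symmetries of a generic coaction, {\em Math. Ann.} {\bf 314} (1999), 763--780.

\bibitem{ba1} T. Banica, The planar algebra of a coaction, {\em J. Operator Theory} {\bf 53} (2005), 119--158.

\bibitem{ba2} T. Banica, Quantum automorphism groups of homogeneous graphs, {\em J. Funct. Anal.} {\bf 224} (2005), 243--280.

\bibitem{ba3} T. Banica, Homogeneous quantum groups and their easiness level, {\tt arXiv:1806.06368}.

\bibitem{bb} T. Banica and J. Bichon, Quantum groups acting on 4 points, {\em J. Reine Angew. Math.} {\bf 626} (2009), 75--114.

\bibitem{bc} T. Banica and B. Collins, Integration over quantum permutation groups, {\em J. Funct. Anal.} {\bf 242} (2007), 641--657.

\bibitem{bcs} T. Banica, S. Curran and R. Speicher, Classification results for easy quantum groups, {\em Pacific J. Math.} {\bf 247} (2010), 1--26.

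\bibitem{fr} A. Freslon, The intermediate quantum permutation problem, notes on joint work with R. Speicher (2025). See also \cite[Appendix A]{mc}.

\bibitem{gj} S.K. Ghosh and C. Jones, Annular representation theory for rigid $\c^*$-tensor categories, {\em J. Funct. Anal.} {\bf 270} (2016), 1537--1584.

\bibitem{go} W.T. Gowers, Quasirandom groups, {\em Combin. Probab. Comput.} {\bf 17} (2008), 363--387.

\bibitem{imp} M. Izumi, S. Morrison, D. Penneys, E. Peters and N. Snyder, Subfactors of index exactly 5, {\em Bull. Lond. Math. Soc.} {\bf 47} (2015), 257--269.

\bibitem{jo} V.F.R. Jones, Quadratic tangles in planar algebras, {\em Duke Math. J.} {\bf 161} (2012), 2257--2295.

\bibitem{jr} V.F.R. Jones and S. Reznikoff, Hilbert space representations of the annular Temperley--Lieb algebra, {\em Pacific J. Math.} {\bf 228} (2006), 219--249.

\bibitem{kl} L.H. Kauffman and S. Lins, Temperley--Lieb recoupling theory and invariants of 3-manifolds, Princeton University Press (1994).

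\bibitem{mc} J.P. McCarthy, Maximality levels of the classical permutation group in the quantum permutation group, {\tt arXiv:2603.21759}, version of October 2026.

\bibitem{pv} S. Popa and S. Vaes, Representation theory for subfactors, $\lambda$-lattices and $\c^*$-tensor categories, {\em Comm. Math. Phys.} {\bf 340} (2015), 1239--1280.

\bibitem{sx} P. Sarnak and X. Xue, Bounds for multiplicities of automorphic representations, {\em Duke Math. J.} {\bf 64} (1991), 207--227.

\bibitem{sc} A. Schopieray, Norm, trace, and formal codegrees of fusion categories, {\tt arXiv:2005.13760}.

\bibitem{si} C.L. Siegel, The trace of totally positive and real algebraic integers, {\em Ann. of Math.} {\bf 46} (1945), 302--312.

\bibitem{vv} S. Vaes and M. Valvekens, Property (T) discrete quantum groups and subfactors with triangle presentations, {\em Adv. Math.} {\bf 345} (2019), 382--428.

\bibitem{wa} S. Wang, Quantum symmetry groups of finite spaces, {\em Comm. Math. Phys.} {\bf 195} (1998), 195--211.

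\bibitem{wo} S.L. Woronowicz, Tannaka--Krein duality for compact matrix pseudogroups. Twisted $SU(N)$ groups, {\em Invent. Math.} {\bf 93} (1988), 35--76.

\bibitem{zu} A. \.Zuk, Property (T) and Kazhdan constants for discrete groups, {\em Geom. Funct. Anal.} {\bf 13} (2003), 643--670.

\end{thebibliography}
\end{document}
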